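# Mixed finite elements for the many-electron Schrödinger problem: guaranteed lower energy bound and approximation in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive a guaranteed lower bound for the ground state energy of the electronic Schrödinger operator with Coulomb interaction in $\mathbb R^3$. It is the explicitly post-processed value of a convex problem, which couples Raviart–Thomas discretisations of finite clusters through their mean charge. For neutral systems with separated nuclei of bounded charge, the error per electron tends to zero uniformly in the size of the system. No spectral gap, periodicity or decay of correlations is assumed. Consequently, a deterministic classical algorithm encloses the energy of $N$ electrons in an interval of length $\varepsilon N$ in time $\exp(C\varepsilon^{-c})N^c$.

## 1. Introduction

We consider the electronic Schrödinger operator, the basic model of molecules and solids. For nuclei at $R_k\in\mathbb R^3$ with charges $Z_k\in\mathbb N$, it acts on antisymmetric functions of $n$ electrons with spin by

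$$H=\sum_{i=1}^n\Big(-\Delta_{x_i}-\sum_k\frac{Z_k}{|x_i-R_k|}\Big)+\sum_{i<j}\frac1{|x_i-x_j|}+\sum_{k<l}\frac{Z_kZ_l}{|R_k-R_l|}.$$

The ground state energy $E$ of the neutral system is the infimum of the spectrum for $n=N:=\sum_kZ_k$. Since electrons can be sent to infinity, $H\ge E$ also holds for $n<N$. We fix constants $Z$, $r_0\in(0,1]$ and $r_1\in\mathbb N$ and assume that

$$1\le Z_k\le Z,\qquad |R_k-R_l|\ge r_0\quad(k\ne l),\qquad |R_k|\le r_1N.\tag{1.1}$$

Up to translation, the last condition holds for any connected structure with bounded bond lengths.

Every trial function bounds $E$ from above, but lower bounds are much harder to obtain. Bounds of Temple type [Tem28, PM21] need information on excited states, and intermediate problems [BF61] need a solvable base problem. Recent finite element enclosures for Schrödinger operators [CS26, Liu26] mesh the configuration space, which here has dimension $3N$.

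For a small *total* error, the problem in a prescribed orbital basis is QMA-complete [OIWF22]. A fixed error *per electron* is expected to be attainable at polynomial cost, on the grounds of Kohn's nearsightedness principle [Koh96] and of numerical evidence [Lee23]. Rigorous results of this kind exist for spin systems [And51, BBT09, BH16]. They do not cover $H$, whose local state spaces are infinite-dimensional and whose attraction and repulsion can each be of order $N^{5/3}$. The theory of the thermodynamic limit [HLS09] controls these cancellations, but uses translation invariance to identify the energy. To our knowledge, it has remained open whether $E/N$ can be approximated in polynomial time, with or without a guaranteed lower bound.

We answer this question by computing, in time $\exp(C\varepsilon^{-c})N^c$, a number $E_{\rm low}$ with

$$E_{\rm low}\le E\le E_{\rm low}+\varepsilon N .$$

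Our starting point is the lower bound of Gallistl, Hauck, Liang and Peterseim [GHLP24] for the Gross–Pitaevskii energy, which builds on [Gal23]. There, cell averaging commutes with the mixed gradient, lowers the convex terms by Jensen's inequality, and loses only $O(h^2)$ of the mass. For electrons, averaging also preserves antisymmetry. However, the lost mass now carries charge, and a small fraction of missing charge can have an energy much larger than $N$. We therefore keep it as a classical charge with a fixed price. A second use of Jensen's inequality replaces the long-range field by its mean.

The main step of the error analysis shows that this mean-field replacement is accurate for every configuration (1.1). It adapts several known ideas: the positivity argument of [Ons39], the averaging over tilings of [CLY88, GS95], its application to charge fluctuations in [LLS18], and the reflection argument of [Rob71]. Our tilings consist of cubes whose edge length is exponentially distributed.

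## 2. Mixed finite element discretisation

For $0\le\kappa\le1$, we split $1/r=Y_\kappa(r)+w_\kappa(r)$ with

$$Y_\kappa(r):=\frac{e^{-\kappa r}}r,\qquad w_\kappa(r):=\int_0^\kappa e^{-tr}\,dt .$$

The kernels $e^{-t|x|}$ are positive definite. Hence $\|\sigma\|_\kappa^2:=\iint w_\kappa(|x-y|)\,d\sigma\, d\sigma$ defines a seminorm on finite signed measures, which increases with $\kappa$. Set

$$\mu:=\sum_kZ_k\delta_{R_k},\qquad \hat\rho:=\sum_i\delta_{x_i},\qquad T:=-\sum_i\Delta_{x_i},$$

$$V_\kappa(x):=\sum_kZ_kY_\kappa(|x-R_k|),\qquad W_\kappa:=\sum_{i<j}Y_\kappa(|x_i-x_j|),\qquad S_\kappa:=T-\sum_iV_\kappa(x_i)+W_\kappa .$$

Expanding the square shows, for every $n$, that

$$H=S_\kappa+\tfrac12\|\hat\rho-\mu\|_\kappa^2+c_\kappa+\tfrac\kappa2(N-n),\tag{2.1}$$

where $c_\kappa:=\sum_{k<l}Z_kZ_lY_\kappa(|R_k-R_l|)-\frac\kappa2(N+\sum_kZ_k^2)$.

For a scalar or vector measure, let $[\sigma]^2:=\sum_A|\sigma|(A)^2$, where $A$ runs over the half-open unit cubes of the integer lattice. Since $Y_1(\sqrt3)>1/10$, we have

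$$W_\kappa\ge\tfrac1{20}\big([\hat\rho]^2-n\big).\tag{2.2}$$

Let $a_0:=\min\{r_0/2,1/Z\}$. For $0<a\le a_0$, define $y_a(r):=2/a$ if $r<a$ and $y_a(r):=Y_\kappa(r)$ otherwise. Lemma A.1 gives the form inequalities

$$V_\kappa\le-\tfrac{Za}2\Delta+\sum_kZ_k\,y_a(|\cdot-R_k|),\qquad V_\kappa\le-\tfrac12\Delta+B_\kappa,\tag{2.3}$$

with $B_\kappa:=\min\{2N/a_0,\ Z(2/a_0+24r_0^{-3}\kappa^{-2})\}$.

A *state* $\Gamma$ is a statistical mixture of normalised antisymmetric wave functions with finite mean kinetic energy. Their supports and electron numbers are uniformly bounded, and the vacuum $n=0$ is allowed. We write $\langle\cdot\rangle_\Gamma$ for expectations and $\rho=\langle\hat\rho\rangle_\Gamma$ for the density. A state *in a cube* $Q$ has its wave functions in $H^1_0(Q^n)$. We use two standard constructions, see [HLS09, Lew11].

- **Localisation.** Let $\Gamma$ have the one-particle density matrix $\gamma$, and let $0\le\chi\le1$. There is a mixture $\Gamma_\chi$ with one-particle density matrix $\chi\gamma\chi$. Its electron positions arise by retaining each electron of $\Gamma$ independently with probability $\chi(x_i)^2$.
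- **Products.** States in finitely many disjoint cubes have an antisymmetrised product. In it, the kinetic energies add and the configurations in different cubes are independent.

For Lipschitz $\vartheta\colon\mathbb R^3\to[0,\pi/2]$, the IMS formula reads

$$\langle T\rangle_\Gamma=\langle T\rangle_{\Gamma_{\cos\vartheta}}+\langle T\rangle_{\Gamma_{\sin\vartheta}}-\int|\nabla\vartheta|^2\rho .\tag{2.4}$$

Now let $Q$ be a cube with integer vertices, divided into half-open cubic cells $K$ of edge length $h\le a_0$, where $1/h\in\mathbb N$. Let $U_h$ be the cellwise constant functions, and let $\Sigma_h\subset H(\operatorname{div},Q)$ be the lowest-order Raviart–Thomas space on this mesh. The $L^2$-projections onto these spaces are $\pi_h$ and $\Pi_h$. All operators act trivially on spin. The discrete gradient $G_h\colon U_h\to\Sigma_h$ is given by

$$(G_hv_h,\tau_h)_{L^2}=-(v_h,\operatorname{div}\tau_h)_{L^2}\qquad\text{for all }\tau_h\in\Sigma_h .$$

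**Lemma 2.1** (Commuting property [Gal23, GHLP24]). *For $v\in H^1_0(Q)$, we have $G_h\pi_hv=\Pi_h\nabla v$ and $\|v-\pi_hv\|_{L^2}\le\pi^{-1}h\|\nabla v\|_{L^2}$.*

*Proof.* Since $\operatorname{div}\Sigma_h\subset U_h$, we have $(G_h\pi_hv,\tau_h)_{L^2}=-(v,\operatorname{div}\tau_h)_{L^2}=(\nabla v,\tau_h)_{L^2}$. The estimate is Poincaré's inequality on each cell. ∎

Define $V_h|_K:=\sum_kZ_k\,y_h(\operatorname{dist}(R_k,K))$. Let $W_h$ arise from $W_\kappa$ by replacing each term with its infimum over the two cells containing $x_i$ and $x_j$. Given a price $\Lambda\ge0$ and a maximal electron number $n_*$, the discrete Hamiltonian on $\bigoplus_{n\le n_*}\bigwedge^n(U_h\otimes\mathbb C^2)$ is

$$S_h:=(1-\theta)T_h-\sum_iV_h(x_i)+W_h,\qquad T_h:=\sum_i(G_h^*G_h)_i,$$

where

$$\theta:=\tfrac12Zh+n_*\big(\Lambda+\|V_h\|_{L^\infty(Q)}\big)\pi^{-2}h^2 .$$

We always assume the computable condition $\theta\le1$. Mixtures of normalised functions from the summands of this space are called *discrete states*.

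## 3. Guaranteed lower energy bound

The next lemma carries the argument of [GHLP24] over to fermions.

**Lemma 3.1** (Cell averaging). *Let $\Gamma$ be a state in $Q$ with at most $n_*$ electrons. There is a discrete state $\Gamma_h$ whose density satisfies $\rho_h(K)\le\rho(K)$ for all cells, and*

$$\langle S_h\rangle_{\Gamma_h}+\Lambda(\rho-\rho_h)(Q)\le\langle S_\kappa\rangle_\Gamma .$$

*Proof.* By linearity, it suffices to treat one normalised $n$-electron function $\psi$. Its average $\psi_h:=\pi_h^{\otimes n}\psi$ is antisymmetric. Let $\Gamma_h$ consist of $\psi_h/\|\psi_h\|$ with weight $\|\psi_h\|^2$ and of the vacuum with weight $\|\psi-\psi_h\|^2$. Lemma 2.1, applied in each variable, gives

$$(\psi_h,T_h\psi_h)\le\langle T\rangle_\psi,\qquad\|\psi-\psi_h\|^2\le\sum_i\|(1-\pi_h)_i\psi\|^2\le\pi^{-2}h^2\langle T\rangle_\psi .$$

Any function $f$ that is constant on products of cells commutes with $\pi_h^{\otimes n}$, so that

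$$(\psi,f\psi)=(\psi_h,f\psi_h)+(\psi-\psi_h,f(\psi-\psi_h)).$$

The choice $f=\hat\rho(K)$ shows that $\rho_h(K)\le\rho(K)$ and $(\rho-\rho_h)(Q)=n\|\psi-\psi_h\|^2$. Next, choose $f=W_h-\sum_iV_h(x_i)\ge-n\|V_h\|_{L^\infty}$. With (2.3) for $a=h$, we obtain

$$\langle S_\kappa\rangle_\psi\ge(1-\tfrac12Zh)\langle T\rangle_\psi+(\psi,f\psi)\ge(1-\theta)\langle T\rangle_\psi+(\psi_h,f\psi_h)+\Lambda n\|\psi-\psi_h\|^2 .$$

The claim follows since $\theta\le1$. ∎

For small systems, a single cube suffices. Fix an integer $b\ge r_1N$ and set $Q_b:=(-3b,3b)^3$ and $e_b:=N^2/b+3N/b^2$.

**Theorem 3.2** (Lower bound from one cube). *For $Q=Q_b$, $\kappa=\Lambda=0$ and $n_*=N$, we have*

$$E_h^{\rm box}:=\min\operatorname{spec}S_h+c_0-e_b\le E .$$

*Proof.* Let $\Gamma_0$ be an $N$-electron state and $\vartheta:=\frac\pi2\min\{1,b^{-1}\operatorname{dist}(\cdot,[-2b,2b]^3)\}$. Then $\Gamma:=(\Gamma_0)_{\cos\vartheta}$ is a state in $Q_b$ with at most $N$ electrons. Localisation decreases the repulsion, and $V_0\le N/b$ where $\vartheta>0$. Thus (2.4) gives

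$$\langle H\rangle_\Gamma\le\langle H\rangle_{\Gamma_0}+e_b.\tag{3.1}$$

Apply Lemma 3.1 to $\Gamma$ and take the infimum over $\Gamma_0$. ∎

For large systems, we use shifted families of clusters, as in [Bak94]. Fix $\kappa\in(0,1]$, $\Lambda\ge0$ and integers $g,J\ge2$, and set

$$\ell:=J(g+2),\qquad n_*:=\big\lceil\ell^3\big(1+20(\Lambda+B_\kappa)\big)\big\rceil .$$

For $j=1,\dots,J$, let $D_j$ be the set of points with at least one coordinate in $j(g+2)+[0,g+2)+\ell\mathbb Z$. Every point belongs to at most three of the sets $D_j$. The complement of $D_j$ consists of cubes. Enlarging them by one unit on each side gives the *clusters*, which have edge length $\ell-g$ and mutual distance at least $g$. Let $\mathcal Q_j$ be the family of clusters that meet $Q_b$, and let $\Omega:=[-3b-\ell,3b+\ell]^3$.

An *admissible pair* consists of discrete states $(\Gamma_{h,Q})_{Q\in\mathcal Q_j}$, with total density $\rho_h$, and a measure $\lambda\ge0$ on $\Omega$ such that

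$$\lambda(\Omega)\le N,\qquad\lambda(K)\ge\rho_h(K)\quad\text{for all cells }K .$$

Let $E_{h,j}$ be the infimum, over admissible pairs, of the convex functional

$$\mathcal E_h:=\sum_{Q\in\mathcal Q_j}\langle S_h\rangle_{\Gamma_{h,Q}}+\tfrac12\|\lambda-\mu\|_\kappa^2+\Lambda(\lambda-\rho_h)(\Omega).\tag{3.2}$$

Our first main result holds for every choice of these parameters.

**Theorem 3.3** (Lower bound from clusters). *We have*

$$E_h^{\rm pp}:=\min_jE_{h,j}+c_\kappa-e_b-\frac{3N}J(\Lambda+B_\kappa+3)\le E .$$

*Proof.* Let $\Gamma$ be the state in (3.1). Identity (2.1) and Jensen's inequality give

$$\langle H\rangle_\Gamma\ge\langle S_\kappa\rangle_\Gamma+\tfrac12\|\rho-\mu\|_\kappa^2+c_\kappa .$$

Choose $j$ with $\rho(D_j)\le3N/J$. Put $\vartheta:=\frac\pi2\min\{1,\operatorname{dist}(\cdot,\mathbb R^3\setminus D_j)\}$, and let $\Gamma_Q$ be the localisation of $\Gamma$ by $1_Q\cos\vartheta$. We use (2.4), apply (2.3) to $\Gamma_{\sin\vartheta}$, and drop all repulsion except that within each $\Gamma_Q$. This yields

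$$\langle S_\kappa\rangle_\Gamma\ge\sum_Q\langle S_\kappa\rangle_{\Gamma_Q}-(B_\kappa+3)\rho(D_j).$$

The mass lost in this localisation is at most $\rho(D_j)$.

For $n>n_*$ electrons in a cluster, $[\hat\rho]^2\ge n^2/\ell^3$, so (2.2) and (2.3) imply $S_\kappa\ge\Lambda n$. Replacing these components of $\Gamma_Q$ by the vacuum therefore releases at least the energy $\Lambda$ per unit of lost mass. We apply Lemma 3.1 to the resulting states. Together with $\lambda:=\rho$, the discrete states form an admissible pair, and

$$\mathcal E_h\le\langle S_\kappa\rangle_\Gamma+\tfrac12\|\rho-\mu\|_\kappa^2+(\Lambda+B_\kappa+3)\rho(D_j).$$

Combining these estimates with (3.1) proves the theorem. ∎

## 4. A priori error analysis

We bound the error by turning a discrete minimiser into a trial state for $H$.

**Remark 4.1** (Constants). The symbols $\lesssim$, $O(\cdot)$ and $C$, and the phrases "sufficiently small" and "sufficiently large", involve only constants that depend on $Z$, $r_0$ and $r_1$.

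Placing $Z_k$ electrons in fixed smooth orbitals in each ball $B(R_k,r_0/2)$ gives $\langle S_1\rangle+c_1\lesssim N$. It also gives $\|\hat\rho-\mu\|_1^2\lesssim N$ by Lemma A.2. Hence (2.1) shows that

$$E\le CN.\tag{4.1}$$

We set $M:=\sup_x\sum_ke^{-\kappa|x-R_k|/4}\lesssim\min\{N,\kappa^{-3}\}$ and $\eta:=hn_*^2(n_*+M+\Lambda)$.

**Lemma 4.2** (Lifting of discrete states). *If $\eta$ is sufficiently small, then $\theta\le1$ and*

$$T_h\le4S_h+CB_\kappa n.\tag{4.2}$$

*Moreover, for every discrete state $\Gamma_h$ there is a state $\Gamma$ in $Q$ with the same distribution of $n$ and*

$$\langle S_\kappa\rangle_\Gamma\le\langle S_h\rangle_{\Gamma_h}+C\eta\langle T_h+n\rangle_{\Gamma_h},\qquad\|\rho-\rho_h\|_{L^1}\le\eta\langle T_h+n\rangle_{\Gamma_h}.$$

*Proof.* Let $d(x)$ be the distance to the nearest nucleus. Hardy's inequality on the disjoint balls $B(R_k,r_0/2)$ gives $d^{-2}\lesssim1-\Delta$. We use $|Y_\kappa'(r)|=e^{-\kappa r}(1+\kappa r)r^{-2}$ and distinguish the cases $|x-R_k|\le4h$ and $|x-R_k|>4h$. This yields

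$$V_h\lesssim\frac M{\max\{h,d\}},\qquad V_h-V_\kappa\lesssim\frac{Mh}{d^2},\qquad 0\le W_\kappa-W_h\lesssim\sum_{i<j}\frac h{|x_i-x_j|^2}.\tag{4.3}$$

In particular, $\theta\lesssim\eta$.

Let $\psi_h$ be a normalised discrete $n$-electron function and $t:=(\psi_h,T_h\psi_h)$. With the isometry of Lemma A.3, put $\psi:=I_h^{\otimes n}\psi_h$. Then $\langle T\rangle_\psi\le t$, and a telescoping sum gives $\|\psi-\psi_h\|\le h\sqrt{nt}$. The density estimate follows from $\|\rho-\rho_h\|_{L^1}\le2n\|\psi-\psi_h\|$.

For $f:=W_h-\sum_iV_h(x_i)$, (4.3) and Hardy's inequality give

$$\|f\|_{L^\infty}\lesssim n(n+M)/h,\qquad\|f\psi\|\lesssim(n+M)\sqrt{n(t+n)} .$$

Therefore

$$|(\psi,f\psi)-(\psi_h,f\psi_h)|\le2\|f\psi\|\|\psi-\psi_h\|+\|f\|_{L^\infty}\|\psi-\psi_h\|^2\lesssim\eta(t+n).$$

The last two bounds in (4.3) and Hardy's inequality now imply

$$\langle S_\kappa-T\rangle_\psi\le(\psi_h,f\psi_h)+C\eta(t+n).$$

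This proves the energy estimate. By (2.3), the left-hand side is at least $-t/2-B_\kappa n$, which gives (4.2). Mixtures are treated by linearity. ∎

**Theorem 4.3** (Error estimate for one cube). *If $hN^3$ is sufficiently small, then $0\le E-E_h^{\rm box}\le ChN^5+e_b$.*

*Proof.* Here $\eta\lesssim hN^3$ and $B_0\lesssim N$. Comparison with the vacuum shows that $\min\operatorname{spec}S_h\le0$. By (4.2), a discrete ground state thus has $\langle T_h\rangle\lesssim N^2$. Its lifting has at most $N$ electrons and hence an energy of at least $E$. Lemma 4.2 gives the claim. ∎

For the cluster bound, we tie all parameters to one large integer $L$:

$$\kappa=L^{-1},\quad g=L^2,\quad\Lambda=L^{20},\quad J=L^{21},\quad h=L^{-510},\quad b=r_1NL.\tag{4.4}$$

The exponents are not optimised. They give $B_\kappa\lesssim L^2$, $\ell\lesssim L^{23}$, $n_*\lesssim L^{89}$ and $\eta\lesssim L^{-243}$, independently of $N$. We pass from (3.2) to $H$ through the mean-field energy

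$$\mathcal F(\Gamma):=\langle S_\kappa\rangle_\Gamma+\tfrac12\|\rho-\mu\|_\kappa^2+c_\kappa .$$

The first step converts classical charge back into electrons.

**Lemma 4.4** (Removal of the classical charge). *Let $L$ be sufficiently large. Let $\Gamma$ be a state and $\nu\ge0$ a measure of mass $m$ such that $\rho(\mathbb R^3)+m\le N$ and*

$$\mathcal G:=\langle S_\kappa\rangle_\Gamma+\tfrac12\|\rho+\nu-\mu\|_\kappa^2+\Lambda m\le CN .$$

*Then some state $\tilde\Gamma$ with mean electron number at most $N$ satisfies $\mathcal F(\tilde\Gamma)\le\mathcal G+c_\kappa+O(N/L)$.*

*Proof.* We may assume that $m>0$. By (2.2) and (2.3),

$$[\rho]^2+\|\rho+\nu-\mu\|_\kappa^2\lesssim L^2N,\qquad m\lesssim L^{-18}N .$$

A perturbation of size $O(L^{-2}\sqrt N)$ in $\|\cdot\|_\kappa$ thus changes the quadratic term by $O(N/L)$. We call such perturbations negligible.

*Step 1: spreading the charge.* Let $\mu'$ arise by distributing each nucleus uniformly over a ball of radius $L^{-4}$. By Lemma A.2, $\mu-\mu'$ is negligible.

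Let $\beta$ be the Bessel kernel with Fourier multiplier $\hat\beta(k)=\kappa(|k|^2+\kappa^2)^{-1/2}$. It is a probability density in $L^{6/5}$, and $\|\cdot\|_\kappa=\|\beta*\cdot\|_{\rm C}$, where $\|f\|_{\rm C}^2:=\iint f(x)f(y)|x-y|^{-1}$. Put $\sigma:=\beta*(\mu'-\rho)$. In the spirit of [LS69], let $\nu'$ minimise $\|\sigma-\nu'\|_{\rm C}$ subject to

$$0\le\nu'\le\sigma_+,\qquad\textstyle\int\nu'\le m .$$

This set is convex and weakly compact in $L^{6/5}$, so a minimiser exists.

Let $u:=|\cdot|^{-1}*(\sigma-\nu')$. The mass constraint has a multiplier $t\ge0$ with $t\int\nu'=tm$. Almost everywhere, $\nu'=\sigma_+$ on $\{u>t\}$ and $\nu'=0$ on $\{u<t\}$. Testing $-\Delta u=4\pi(\sigma-\nu')$ with $(u-t)_+$ shows that $u\le t$. Hence $\int u\,\nu'=tm\ge\int u\,(\beta*\nu)$, and expanding the square gives

$$\|\sigma-\nu'\|_{\rm C}\le\|\sigma-\beta*\nu\|_{\rm C}=\|\rho+\nu-\mu'\|_\kappa .$$

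From $\nu'\le\beta*\mu'$, we get $\nu'\lesssim L^{12}$ and $\nu'(A)\lesssim1$ for all unit cubes $A$. In particular, $[\nu']^2\lesssim m$. Since $|k|^{-2}(1-\hat\beta)^2\le|k|^{-2}(1-\hat\beta^2)\le L^2$, we also have

$$\|\nu'-\beta*\nu'\|_{\rm C}^2\le4\pi L^2\|\nu'\|_{L^2}^2\lesssim L^{14}m\lesssim L^{-4}N .$$

Altogether,

$$\|\rho+\nu'-\mu\|_\kappa\le\|\rho+\nu-\mu\|_\kappa+CL^{-2}\sqrt N .$$

This remains true after restricting $\nu'$ to a large ball, which we do.

*Step 2: realising the charge.* Put $\delta:=L^{-5}$ and $q_A:=\rho(A)+\nu'(A)/\delta$. In each unit cube $A$, fill the lowest $n_A$ Dirichlet orbitals, where $n_A\in\{\lfloor q_A\rfloor,\lceil q_A\rceil\}$ is random with mean $q_A$. Let $\Gamma'$ be the product state. Each realisation is a Slater determinant with density at most $8n_A$ and kinetic energy $O(n_A^2)$ in $A$. The exchange term is non-positive and $\int Y_\kappa=4\pi L^2$. Therefore

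$$\delta\langle S_\kappa\rangle_{\Gamma'}\le C\delta L^2\sum_A(q_A^2+q_A)\lesssim L^2(\delta L^2N+m/\delta)\lesssim N/L .$$

Also $-\delta\langle S_\kappa\rangle_\Gamma\le\delta B_\kappa N\lesssim N/L$.

Let $\tilde\Gamma:=(1-\delta)\Gamma+\delta\Gamma'$, with density $\tilde\rho$. On each $A$, the measure $\tilde\rho-\rho-\nu'$ has mass zero and total variation at most $2\delta q_A$. It is therefore negligible by Lemma A.2, and $\tilde\rho(\mathbb R^3)\le N$. ∎

The electron number of our trial states fluctuates. The next lemma bounds the effect of a surplus.

**Lemma 4.5** (Surplus electrons). *For any state, with $z:=(n-N)_+/N$, we have*

$$E\le\langle H\rangle+C\big\langle zN+z^2N^{5/3}+zN^{5/6}\|\hat\rho-\mu\|_1\big\rangle .$$

*Proof.* It suffices to consider a fixed $n>N$. Put $\alpha:=N/n$, so that $1-\alpha\le z$. Tracing out $n-N$ electrons multiplies the one-body terms by $\alpha$ and the repulsion by at most $\alpha^2$. Thus

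$$E\le\alpha\langle H\rangle+(1-\alpha)\big(c_0-\alpha\langle W_0\rangle\big).$$

By (2.1) and (2.3), $H\ge-Cn$, so $\alpha\langle H\rangle\le\langle H\rangle+CzN$. Moreover, $c_0\le\frac12\|\mu\|_1^2+CN$ and

$$W_0\ge\tfrac12\|\hat\rho\|_1^2-\tfrac n2\ge\tfrac12\|\mu\|_1^2-\|\mu\|_1\|\hat\rho-\mu\|_1-\tfrac n2 .$$

The separation of the nuclei gives $\|\mu\|_1^2\lesssim N^{5/3}$, and the claim follows. ∎

We now show that little is lost by the use of Jensen's inequality for the long-range field. Write $\omega:=L^{-1}\log L$.

**Lemma 4.6** (Accuracy of the mean field). *Let $L\ge3$ and $N\ge L^{12}$. Every state $\Gamma$ with mean electron number $\bar n\le N$ satisfies $E\le\mathcal F(\Gamma)+C\sqrt\omega\,N$.*

*Proof.* By (4.1), we may assume that $\mathcal F(\Gamma)\le CN$.

*Step 1: a priori bounds.* Let $\xi:=\hat\rho-\rho$ and

$$v(t):=\Big\langle\iint e^{-t|x-y|}\,d\xi\,d\xi\Big\rangle_\Gamma\ge0,\qquad X:=\|\rho-\mu\|_1^2+\int_\kappa^1v(t)\,dt .$$

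Comparing (2.1) for the parameters $\kappa$ and $1$ gives

$$\langle S_1\rangle_\Gamma+\tfrac12X+c_1+\tfrac12(N-\bar n)=\mathcal F(\Gamma)+\tfrac\kappa2(N-\bar n).\tag{4.5}$$

With (2.2) and (2.3), we infer that

$$\big\langle T+W_1+[\hat\rho]^2\big\rangle_\Gamma+\int V_1\rho+X\lesssim N,\qquad\sup_{t\ge1}v(t)\lesssim\langle[\hat\rho]^2\rangle_\Gamma\lesssim N.\tag{4.6}$$

*Step 2: cutting the correlations.* Tile $\mathbb R^3$ by a cubic lattice with uniformly random orientation and translation. Its edge length $s$ is exponentially distributed with mean $L/2$. Write $x\sim y$ if $x$ and $y$ lie in the same tile.

Let $\varrho\le\sqrt3$ be the distance from a uniform point of the unit cube to its boundary along a uniform direction, taken independently of $s$. Then

$$\mathbb P(x\sim y)=\mathbb P(s\varrho>|x-y|)=\mathbb E\,e^{-\zeta|x-y|},\qquad\zeta:=\frac2{L\varrho}\ge\kappa .$$

Since $\mathbb P(\varrho<r)\le6r$, we have $\mathbb E\min\{\zeta,1\}\lesssim\omega$.

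Now sample the electron configurations in the tiles $Q$ independently, each from its marginal law under $\Gamma$. Denote the corresponding expectation by $\langle\cdot\rangle_\times$. The density remains $\rho$, and

$$\langle\|\hat\rho-\mu\|_1^2\rangle_\times=\|\rho-\mu\|_1^2+\sum_Q\langle\|1_Q\xi\|_1^2\rangle_\Gamma .$$

Because $w_1(r)e^{-\zeta r}=\int_\zeta^{1+\zeta}e^{-tr}dt$, the mean of the last sum over the tilings equals

$$\mathbb E\int_\zeta^{1+\zeta}v(t)\,dt\le\int_\kappa^1v(t)\,dt+C\omega N .$$

The uncontrolled range $t<\kappa$ no longer appears.

From now on, we condition on $s\ge4$. This multiplies means of non-negative quantities by at most $e^{8/L}$. Therefore

$$\mathbb E\langle\|\hat\rho-\mu\|_1^2\rangle_\times\le X+C\omega N.\tag{4.7}$$

Let $D$ be the set of points within distance $2$ of the faces of the tiling. Since now $\mathbb E\,s^{-1}\lesssim\omega$, we have

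$$\mathbb P(x\in D)\lesssim\omega,\qquad\mathbb P(x\not\sim y)\lesssim\omega|x-y|.\tag{4.8}$$

*Step 3: restoring the boundary conditions.* The wave functions of $\Gamma_{1_Q}$ lie in $H^1(Q^n)$. Applying the isometry of Lemma A.4 to every electron gives a state in $Q$. Let $\Gamma'$ be the product of these states.

If $x_i'$ are the positions in $\Gamma'$, then the points $x_i:=\Phi(x_i')$ have the independent law of Step 2. We have $x_i'=x_i$ unless $x_i\in D$, and always $|x_i'-x_i|\lesssim1$. Moreover, $|x_i-x_j|\lesssim|x_i'-x_j'|$. Within one tile, this holds because $\Phi$ is Lipschitz. For different tiles, it holds because $x_i'$ and $x_j'$ keep a fixed distance from the faces. Consequently,

$$Y_1(|x_i'-x_j'|)\lesssim Y_1(|x_i-x_j|).$$

Let $\tau$ be the kinetic energy density of $\Gamma$, and define

$$\mathcal R:=\int_D\big(\tau+(1+V_1)\rho\big)+\Big\langle\sum_{i\ne j}1_D(x_i)Y_1(|x_i-x_j|)\Big\rangle_\Gamma+\iint_{x\not\sim y}Y_1(|x-y|)\rho(x)\rho(y).$$

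By (4.6) and (4.8), $\mathbb E\mathcal R\lesssim\omega N$. The pair density of the independent law agrees with that of $\Gamma$ for $x\sim y$, and equals $\rho(x)\rho(y)$ otherwise. Lemma A.4 and the preceding observations thus give

$$\langle S_1\rangle_{\Gamma'}\le\langle S_1\rangle_\Gamma+C\mathcal R .$$

By Lemma A.2, $\|\sum_i(\delta_{x_i'}-\delta_{x_i})\|_1^2\lesssim[\sum_{x_i\in D}\delta_{x_i}]^2$. The expectation of the right-hand side is $O(\mathcal R)$, by (2.2) applied to the electrons in $D$. The triangle inequality and (4.7) yield

$$\mathbb E\langle\|\hat\rho-\mu\|_1^2\rangle_{\Gamma'}\le X+C\sqrt\omega\,N\lesssim N .$$

Since $\Gamma'$ has mean electron number $\bar n$, (2.1) and (4.5) show that

$$\mathbb E\langle H\rangle_{\Gamma'}\le\mathcal F(\Gamma)+C\sqrt\omega\,N .$$

*Step 4: fixing the electron number.* By independence of the tiles,

$$\mathbb E\langle(n-\bar n)^2\rangle_{\Gamma'}\le\mathbb E\sum_Q\langle\hat\rho(Q)^2\rangle_\Gamma\lesssim\mathbb E s^3\,\langle[\hat\rho]^2\rangle_\Gamma\lesssim L^3N .$$

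As $\bar n\le N$, this gives $\mathbb E\langle z^2\rangle_{\Gamma'}\lesssim L^3/N$. Lemma 4.5 and the Cauchy–Schwarz inequality imply

$$E\le\mathbb E\langle H\rangle_{\Gamma'}+C\big(L^3N^{2/3}+L^{3/2}N^{5/6}\big).$$

For $N\ge L^{12}$, the last term is $O(L^{-1/2}N)$. ∎

These lemmas combine to give our second main result.

**Theorem 4.7** (Error estimate uniform in the system size). *For the parameters (4.4), with $L$ sufficiently large and $N\ge L^{12}$, we have*

$$0\le\frac{E-E_h^{\rm pp}}N\lesssim\Big(\frac{\log L}L\Big)^{1/2}.$$

*Proof.* The two subtracted terms in $E_h^{\rm pp}$ are $O(N/L)$. Choose $j$ and an admissible pair with $\mathcal E_h\le\min_jE_{h,j}+1$. Theorem 3.3 and (4.1) give $\mathcal E_h\le CN$. By (4.2),

$$\sum_Q\langle T_h+n\rangle_{\Gamma_{h,Q}}+\|\lambda-\mu\|_\kappa^2\lesssim L^2N.\tag{4.9}$$

Let $\Gamma$ be the product of the liftings from Lemma 4.2. Each cluster contains at most $n_*$ electrons. The repulsion between different clusters is thus at most $CNn_*\sum_{i\ge1}i^2e^{-i\kappa g}\lesssim N/L$. Hence

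$$\langle S_\kappa\rangle_\Gamma\le\sum_Q\langle S_h\rangle_{\Gamma_{h,Q}}+CN/L .$$

Split $\lambda=\lambda_1+\nu$, where $\lambda_1:=\sum_K\frac{\rho_h(K)}{\lambda(K)}\lambda|_K$ with $0/0:=0$. Then $\nu\ge0$ has mass $(\lambda-\rho_h)(\Omega)$. The measure $\lambda_1-\rho_h$ has mass zero on each cell, and $\rho_h-\rho$ has mass zero on each cluster. Transport along segments therefore gives $\lambda_1-\rho=\operatorname{div}P$, where $P$ is supported in the closed clusters and

$$|P|(\overline Q)\lesssim h\rho_h(Q)+\ell\|\rho-\rho_h\|_{L^1(Q)}\lesssim\ell\min\big\{n_*,\ \eta\langle T_h+n\rangle_{\Gamma_{h,Q}}\big\}.$$

By (4.9), $[P]^2\lesssim\ell^2n_*\eta L^2N\lesssim L^{-106}N$. Also $[\operatorname{div}P]^2\lesssim n_*N\lesssim L^{89}N$. Lemma A.2 thus gives $\|\lambda_1-\rho\|_\kappa^2\lesssim L^{-4}N$.

It follows that $\Gamma$ and $\nu$ satisfy the assumptions of Lemma 4.4, with $\mathcal G\le\mathcal E_h+CN/L$. Lemmas 4.4 and 4.6 yield $E\le\mathcal E_h+c_\kappa+C\sqrt\omega\,N$, which proves the theorem. ∎

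## 5. Computational cost

It remains to evaluate the bounds. We assume that the nuclear positions are rational, and we suppress a polynomial factor in their bit length.

**Theorem 5.1** (Approximation in polynomial time). *Fix $Z$, $r_0$ and $r_1$. There is a deterministic classical algorithm which, given a configuration (1.1) and $\varepsilon\in(0,1)$, returns a number $E_{\rm low}$ with*

$$E_{\rm low}\le E\le E_{\rm low}+\varepsilon N .$$

*Its running time is at most $\exp(C\varepsilon^{-c})N^c$, where $c$ is an absolute constant.*

*Proof.* Let $L:=\lceil C\varepsilon^{-3}\rceil$ with $C$ sufficiently large. We compute one of the two lower bounds up to a known tolerance $O(N/L)$ and subtract this tolerance.

If $N<L^{12}$, we use $E_h^{\rm box}$ with $b=r_1NL$ and $h=(N^4L)^{-1}$. By Theorem 4.3, its error is $O(N/L)$. The matrix $S_h$ has dimension $\exp(O(L^{12}\log L))$.

If $N\ge L^{12}$, we use $E_h^{\rm pp}$ and Theorem 4.7. There are $J$ problems (3.2), each with $O((NL)^3)$ clusters. The matrix of each cluster has dimension $\exp(O(L^{89}\log L))$.

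We solve each problem by the Frank–Wolfe method, see [Jag13], starting from the vacuum and $\lambda=0$. The only nonlinear term of (3.2) is quadratic, and admissible measures satisfy $\|\lambda-\lambda'\|_\kappa^2\le2N^2$. Suppose that the linearised problems are solved up to an error $\delta$. For the step sizes $\alpha_k=2/(k+2)$, the errors $d_k$ in the objective obey

$$d_{k+1}\le(1-\alpha_k)d_k+\alpha_k\delta+\alpha_k^2N^2 .$$

By induction, $d_k\le\delta+4N^2/(k+2)$ for $k\ge1$. With $\delta=N/L$, it therefore suffices to take $NL$ steps.

The linearised problem at $\lambda$ involves the potential $\phi:=w_\kappa*(\lambda-\mu)$. It is optimal to place the mass $\rho_h(K)$ where $\phi$ is smallest in $K$, and any surplus where $\phi$ is smallest in $\Omega$. As $\phi$ is $N$-Lipschitz, a search on a grid of spacing $h/N$ is accurate enough. Let $\phi_h$ denote the cellwise minima.

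For every cluster and every $n\le n_*$, we compute an approximate lowest eigenpair of $S_h+\sum_i\phi_h(x_i)$. The weights of these vectors and the surplus mass then solve a linear program, whose only coupling constraint is that the total mass be at most $N$. All these operations, including the precision they require, have a cost polynomial in $N$, $L$ and the matrix dimension. ∎

**Remark 5.2** (Small total error). By Theorem 4.3, a total error $\delta$ is attained by a two-body Hamiltonian with a number of orbitals polynomial in $N$ and $1/\delta$. The ground state energy problem for such Hamiltonians belongs to QMA [LCV07]. Under (1.1), the continuum problem with inverse polynomial precision therefore belongs to QMA as well.

## 6. Conclusion

Cell averaging in a mixed discretisation gives guaranteed lower energy bounds for interacting electrons, provided that the charge it removes is kept in the long-range field. The resulting bound is asymptotically exact per electron, uniformly over all neutral configurations (1.1), including metallic and disordered ones. At a fixed accuracy per electron, the ground state energy can thus be computed classically in polynomial time. The parameters (4.4) are far too large for practical computations, and we do not claim that the rates are sharp. Theorem 3.3 itself holds for all parameters with $\theta\le1$.

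## Appendix A. Collection of auxiliary bounds

**Lemma A.1** (Nuclear attraction). *The inequalities (2.3) hold.*

*Proof.* The field $\frac12(1-|x|/a)\,x/|x|$ has divergence $|x|^{-1}-\frac3{2a}$ and vanishes for $|x|=a$. Integration by parts and Young's inequality give

$$\int_{B(0,a)}\frac{|v|^2}{|x|}\le\frac2a\int_{B(0,a)}|v|^2+\frac a2\int_{B(0,a)}|\nabla v|^2 .$$

Summing over the disjoint balls $B(R_k,a)$ proves the first inequality.

For the second, take $a=a_0$. Then $y_a\le2/a_0$, and at most one nucleus is closer than $r_0/2$ to a given point $x$. For every other nucleus, subharmonicity bounds $Y_\kappa(|x-R_k|)$ by its mean over $B(R_k,r_0/2)$. These means sum to at most $(4\pi\kappa^{-2})/(\pi r_0^3/6)$. ∎

**Lemma A.2** (Displaced charges). *Let $\sigma=\operatorname{div}P$, where $\sigma$ and $P$ are compactly supported finite measures. Then $\|\sigma\|_\kappa^2\lesssim[P]\,([P]+[\sigma])$.*

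Moving a mass $q$ along a segment of length $r$ produces such a field $P$. It is supported on the segment and has total variation $qr$.

*Proof.* It suffices to treat $\kappa=1$. Let $\varphi$ be a smooth radial probability density supported in the unit ball, and write $w_1=\varphi*\varphi*|\cdot|^{-1}+w'$. The first part contributes

$$\|\operatorname{div}(\varphi*P)\|_{\rm C}^2\le4\pi\|\varphi*P\|_{L^2}^2\lesssim[P]^2 .$$

The kernel $w'$ is Lipschitz. By Newton's theorem, it equals $-Y_1$ for $|x|>2$. Near a unit cube $A$, the Lipschitz constant of $w'*\sigma$ is therefore at most $C\sum_{A'}e^{-\operatorname{dist}(A,A')}|\sigma|(A')$. Integration by parts, after mollifying $w'*\sigma$, and Young's inequality for sequences bound the second contribution by $C[P][\sigma]$. ∎

**Lemma A.3** (Conforming lifting). *There is an $L^2$-isometry $I_h\colon U_h\to H^1_0(Q)$ with*

$$\|\nabla I_hv_h\|_{L^2}\le\|G_hv_h\|_{L^2},\qquad\|I_hv_h-v_h\|_{L^2}\le h\|G_hv_h\|_{L^2}.$$

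*Proof.* Let $Q=(0,mh)^3$, and let $s_k$, $k\in\{1,\dots,m\}^3$, be the normalised Dirichlet sine functions. Then $\pi_hs_k=\alpha_ke_k$ with $0<\alpha_k\le1$, where $(e_k)$ is the orthonormal discrete sine basis of $U_h$. This basis diagonalises $G_h^*G_h$, with the eigenvalues

$$\sum_{i=1}^3\frac6{h^2}\,\frac{1-\cos(\pi k_i/m)}{2+\cos(\pi k_i/m)}\ge\|\nabla s_k\|_{L^2}^2 .$$

The inequality follows from the min-max principle, since each summand is the corresponding eigenvalue of conforming linear elements for the one-dimensional Neumann problem. Defining $I_he_k:=s_k$ gives the first bound.

For the second, write $I_hv_h-v_h=(1-\pi_h)I_hv_h+(\pi_hI_hv_h-v_h)$. We have

$$1-\alpha_k\le(1-\alpha_k^2)^{1/2}=\|s_k-\pi_hs_k\|_{L^2}.$$

By Lemma 2.1, both terms thus have norm at most $\pi^{-1}h\|\nabla I_hv_h\|_{L^2}$. ∎

**Lemma A.4** (Folding). *Let $Q$ be a cube of edge length $s\ge4$, and let $D$ be the set of its points within distance $2$ of $\partial Q$. There are functions $p\ge0$ and $\Phi\colon\overline Q\to\overline Q$ with the following properties, in which all constants are absolute.*

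1. *The map $\Phi$ is Lipschitz, $|\Phi(x)-x|\le C$, $\Phi(D)\subset D$, and $\Phi(x)=x$ outside $D$.*
2. *The function $p$ vanishes within a fixed distance of $\partial Q$, and $\Phi$ maps the measure $p^2dx$ to $dx$.*
3. *The $L^2$-isometry $Fv:=p\,(v\circ\Phi)$ maps $H^1(Q)$ into $H^1_0(Q)$, and*
$$\|\nabla Fv\|_{L^2(Q)}^2\le\|\nabla v\|_{L^2(Q)}^2+C\|v\|_{H^1(D)}^2 .$$

*Proof.* Fix a smooth bijection $f\colon[0,2]\to[-1,2]$ with $f'\ge1$ and $f(t)=t$ near $2$. Fix a smooth $\chi\ge0$ with $\chi(t)^2+\chi(-t)^2=1$ and $\chi(t)=0$ for $t\le-1/2$. On $[0,2]$, set $\phi:=|f|$ and $p_1:=\sqrt{f'}\,\chi\circ f$. For integrable $u$,

$$\int_0^2p_1^2\,u\circ\phi\,dt=\int_{-1}^2\chi(t)^2u(|t|)\,dt=\int_0^2u\,dt .$$

Use the mirrored definition on $[s-2,s]$, and set $\phi(t)=t$ and $p_1=1$ in between. Let $\Phi$ act by $\phi$ in each coordinate, and let $p$ be the threefold tensor product of $p_1$. The first two properties follow directly. The third follows from the chain rule, since $Fv=v$ outside $D$ and $\Phi$ has at most eight branches, each with Jacobian of modulus at least one. ∎
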